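\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem*{assumption}{Assumption}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\pp}{\mathsf p}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Long time dynamics for gas dynamics]{Long time dynamics for the one dimensional compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the full system of gas dynamics on the circle. A gas at rest with constant pressure is a stationary state, whatever its entropy profile. We prove that almost every such state, with entropy variations of any size, is almost globally stable: for every $r$, any sufficiently regular perturbation of size $\eps$ of the density, the velocity and the entropy remains smooth and of size $\eps$ for times $\eps^{-r}$. When the entropy is constant, shocks appear after a time of order $\eps^{-1}$. The proof uses the initial entropy as an internal parameter to break the acoustic resonances. It combines a normal form for the low modes with two modified energies for the high modes.
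\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On a compact domain waves do not disperse to infinity, and the long time behavior of small solutions of a Hamiltonian PDE is governed by resonances. When an external parameter, such as a mass or a potential, makes the linear frequencies non-resonant, Birkhoff normal forms give stability for times $\eps^{-r}$, where $\eps$ is the size of the solution and $r$ is arbitrary. This is known for many semilinear equations \cite{BaG,BFM} and for some quasi-linear ones in dimension one \cite{Del,BD}. When there is no such parameter, one may try to modulate the frequencies with the initial datum itself. This idea goes back to Kuksin--P\"oschel \cite{KP} and Bourgain \cite{Bou}. It led to the rational normal forms of Bernier--Faou--Gr\'ebert \cite{BFG}, which Bernier and Gr\'ebert \cite{BG} extended to the generalized KdV and Benjamin--Ono equations, whose nonlinearities are unbounded.

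Gas dynamics looks like the opposite situation. Around a constant state, all the acoustic frequencies are multiples of the first one and the nonlinearity is of top order. For isentropic flows, periodic sound waves of size $\eps$ break after a time of order $\eps^{-1}$ (Lax \cite{Lax}) and then decay (Glimm--Lax \cite{GL}). For the full system, small localized waves also break (John \cite{John}).

However, the periodic problem for the full system has long been suspected to behave differently. Majda and Rosales \cite{MR} observed that sound waves are resonantly reflected by the variations of the entropy. In their asymptotic model, non-breaking waves were found numerically \cite{MRS,SR} and explicitly \cite{Pego}. Simulations of the Euler equations themselves suggest that shocks are avoided at moderate amplitude \cite{KR}. Rigorous results for the Euler equations are few. Shocks do form if the compression is strong compared with the entropy variations \cite{CPZ}. Qu and Xin \cite{QX} constructed weak solutions up to times $\eps^{-2}$ for data $\eps$-close to a constant. Temple and Young \cite{TY} proved that generic entropy profiles support families of small time-periodic solutions. These solutions are very special. To our knowledge, no non-isentropic stationary state was known for which \emph{all} small smooth perturbations avoid shocks beyond the time scale $\eps^{-1}$.

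In this paper we prove that almost every stationary state has this property, up to any polynomial time scale. In the Lagrangian mass coordinate $x\in\T=\mathbb R/2\pi\Z$, the equations read
\begin{equation}\label{E}\tag{Euler}
\partial_tv=\partial_xu,\qquad \partial_tu+\partial_x\,\pp(v,S)=0,\qquad \partial_tS=0,
\end{equation}
where $v$ is the specific volume, $u$ the velocity and $S$ the entropy. The pressure law $\pp$ is smooth and satisfies $\partial_v\pp<0$. A \emph{stationary state} is a smooth triple $(v_*,0,S_*)$ such that $\pp(v_*,S_*)$ is constant. Its sound speed is $c=\sqrt{-\partial_v\pp(v_*,S_*)}$.

To state the result we need some notation. Given a smooth positive function $c$ on $\T$, we define the travel time $y\in\T$ and the \emph{shape} $\sigma$ of $c$ by
\[
\bar c=2\pi\Big(\int_\T c^{-1}\Big)^{-1},\qquad y(x)=\bar c\int_0^xc^{-1},\qquad \sigma(y(x))=\log c(x).
\]
We consider $\sigma$ modulo constants. Each $\sigma\in C^\infty(\T)$ is the shape of a function $c$, which is unique up to a constant factor. For a polytropic gas, $\pp=e^Sv^{-\Gamma}$, we have $\sigma=-S_*/2\Gamma$. So the shape is simply the entropy, expressed in travel time.

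The positive eigenvalues of $-\bar c^{-2}\partial_xc^2\partial_x$ depend only on $\sigma$. We denote their square roots by $\omega_1^-\le\omega_1^+<\omega_2^-\le\omega_2^+<\cdots$, and we write
\[
\omega_n^\pm=n+\alpha_n\pm\gamma_n .
\]
For $j\in\Z$ and finitely supported integer sequences $m,l$, we set
\begin{equation}\label{D}
D_{j,m,l}=j+\sum_{n\ge1}(m_n\alpha_n+l_n\gamma_n),
\end{equation}
and we denote by $K_{m,l}$ the largest $n$ such that $(m_n,l_n)\ne0$, or $1$ if there is none.

\begin{assumption}
The shape $\sigma$ is \emph{non-resonant}: for every $d\ge1$ there exist $\nu,\tau>0$ such that
\begin{equation}\label{NR}\tag{$\mathcal A$}
|D_{j,m,l}|\ge\nu K_{m,l}^{-\tau}\qquad\text{whenever }(j,m)\neq0\text{ and }|m|_1+|l|_1\le d .
\end{equation}
\end{assumption}

\begin{theorem}\label{main}
Let $(v_*,0,S_*)$ be a stationary state whose shape is non-resonant. For all integers $r\ge1$ and $k\ge2$, there exist $s_0,C,\eps_0>0$ such that the following holds. If a smooth initial datum satisfies
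\[
\|(v(0)-v_*,\,u(0),\,S-S_*)\|_{H^{s_0}}\le\eps\le\eps_0,
\]
then the solution of \eqref{E} exists and is smooth for $|t|\le\eps^{-r}$, and on this interval
\[
\|(v(t)-v_*,\,u(t))\|_{H^k}\le C\eps .
\]
\end{theorem}

\begin{theorem}\label{proba}
Let $\kappa>0$. Let $(g_p)_{p\ge1}$ be independent complex random variables with uniformly bounded densities and $\sup_p\mathbb E|g_p|<\infty$. Then
\[
\sigma(y)=\sum_{p\ge1}e^{-\kappa p}\,\mathrm{Re}\,(g_pe^{ipy})
\]
is almost surely non-resonant.
\end{theorem}

The $g_p$ need not be centered or small. For instance, any analytic profile becomes almost surely non-resonant after the addition of an arbitrarily small analytic Gaussian noise. We comment further on these results in Section \ref{comments}.

Compared with \cite{BG}, we face two new problems:
\begin{itemize}
\item there is no dispersion at high frequency to offset the derivative in the nonlinearity, so the normal form has to stop at a low frequency;
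\item the frequencies come in pairs $\omega_n^\pm$ whose splitting may be arbitrarily small, and there is no conservation of momentum to separate them.
\end{itemize}

\section{Strategy of proof and overview of difficulties}

\subsection{Hamiltonian setting}\label{setting}
Since $S$ does not depend on time, \eqref{E} reduces (see Section \ref{end}) to
\begin{equation}\label{sys}
\partial_tU=X(U):=\big(\partial_xu,\ \partial_x[\partial_wW(x,w)]\big),\qquad U=(w,u),
\end{equation}
where $w$ and $u$ have zero mean. Here $W$ is smooth near $\T\times\{0\}$, and
\[
W(x,0)=\partial_wW(x,0)=0,\qquad \partial_w^2W(x,0)=c_0(x)^2,\qquad c_0>0,\qquad \bar c_0=1 .
\]
Write $w=\partial_x\xi$, with $\xi$ of zero mean. Then \eqref{sys} is the canonical system in $(\xi,u)$ associated with $H=\int u^2/2+W(x,w)$. We denote by $H_j$ the homogeneous terms of the Taylor expansion of $H$.

Let $\xi_a,u_a$, with $a=(n,\pm)$, be the coordinates of $\xi,u$ in a real orthonormal basis of eigenfunctions of $-\partial_xc_0^2\partial_x$. We set
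\[
z_a=\frac{\omega_a\xi_a+iu_a}{\sqrt{2\omega_a}},\qquad J_n=|z_{n,+}|^2+|z_{n,-}|^2,\qquad \|U\|_s^2=\sum_{n\geq1}n^{2s+1}J_n .
\]
Then $H_2=\sum\omega_a|z_a|^2$. By elliptic regularity, $\|\cdot\|_s$ is equivalent to the $H^s$ norm of $(w,u)$, for each real $s$. The symplectic form puts $\|\cdot\|_s$ and $\|\cdot\|_{-s-1}$ in duality.

\subsection{Overview of difficulties}

\subsubsection{The internal parameters}
In \cite{BG} the small divisors are functions of the actions, which are almost conserved. Here they are functions of the entropy, which is exactly conserved. So the denominators of the normal form are constant along the flow.

Using the entropy to detune the acoustic modes is also the starting point of \cite{TY}, but we need quantitative bounds of all orders. We obtain them from the two-level mechanism of \cite{BG}. The Fourier mode $2n$ of $\sigma$ moves $\gamma_n$ at first order, but its range is tiny when $n$ is large. On the other hand, finitely many low modes move all the $\alpha_n$ at second order, at a polynomial cost. One of the two effects is always sufficient. As in \cite{BG}, truncating the divisors at a frequency $K=\eps^{-\delta}$ makes the non-resonance condition open.

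\subsubsection{The high modes}
We split the solution as $U=V+Y$, where $V$ is built from the low normal form coordinates and $Y$ is extremely small. We do not put $Y$ in normal form. We use two quadratic quantities instead.

The first one is equivalent to $\|Y\|_k^2$, and its derivative gains one order of regularity. It comes from an approximate straightening of the characteristics, a standard step in \cite{BD}. It shows that $\|Y\|_k$ exceeds $\|Y\|_{-1/2}$ by at most a power of the time.

The second one is the wave action, which is equivalent to $\|Y\|_{-1/2}^2$. It is conserved up to arbitrarily smoothing errors, and this requires no non-resonance condition. We construct it from an operator Riccati equation, as is done for adiabatic states in field theory (see \cite{GW}). The smoothing errors are harmless because $Y$ has almost no low frequencies.

\subsection{Comments on Theorem \ref{main}}\label{comments}
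\begin{itemize}
\item Some assumption on the state is needed, since the conclusion fails for the constant states of a polytropic gas \cite{Lax}.
\item No genericity is required of the perturbation, and the entropy may be perturbed as well. So the theorem applies to open sets of initial data.
\item The index $s_0$ is much larger than $k$, and $\eps_0$ depends on the state. We make no claim about global existence, nor about the regime of \cite{MR}, where sound and entropy waves have comparable sizes.
\item Theorem \ref{dyn} below also shows that the $J_n$ are almost conserved. It applies to any heterogeneous nonlinear string of the form \eqref{sys}.
\end{itemize}

\subsection{Outline of the work}
In Section \ref{NF} we put the low modes in resonant normal form. In Section \ref{SD} we study the small divisors and prove Theorem \ref{proba}. The two modified energies are constructed in Section \ref{ME}. Theorem \ref{main} is proved in Section \ref{DY}.

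\subsection{Notations}\label{notations}
We denote by $\Pi_K$ the projector on the space $E_K$ spanned by the modes $n\le K$. In Sections \ref{NF}, \ref{ME} and \ref{DY}, the integers $k\geq2$ and $M\ge3$ are given, $K=\eps^{-\delta}$, and we assume that the shape of $c_0$ satisfies
\begin{equation}\label{NRK}
|D_{j,m,l}|\ge\nu K^{-\tau}\quad\text{if }(j,m)\ne0,\quad |m|_1+|l|_1\le2M+4,\quad K_{m,l}\le K .
\end{equation}
In the factors $K^C$, the exponent depends only on $k,M,\tau$. It never depends on $\delta$ or on another Sobolev index. Finitely many such factors occur, and $\delta>0$ is so small that each of them is at most $\eps^{-1/4}$.

The constants implicit in $\lesssim$ may depend on $k,M,\nu,\tau$, on the Sobolev indices, on $\min c_0$, and on finitely many derivatives of $W$ on a fixed neighborhood of $\T\times\{0\}$. The number $\eps$ is small in terms of the same quantities and of $\delta$.

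\section{The resonant normal form}\label{NF}

\begin{proposition}\label{nf}
There exist a symplectic diffeomorphism $\Phi$, defined near the origin in $E_K$, and a polynomial $Z$ which Poisson commutes with all the $J_n$, such that
\[
\mathcal X(\zeta):=\dd\Phi(\zeta)^{-1}\,\Pi_KX(\Phi(\zeta))=X_Z(\zeta)+R(\zeta)
\]
and such that the following holds. For each $s\ge1$ and $B>0$, if $\eps$ is small enough, then on the ball $\|\zeta\|_s\le B\eps$ we have
\begin{gather}
\|\Phi^{\pm1}(\zeta)-\zeta\|_s\lesssim\eps^{7/4},\qquad
\|\dd\Phi^{\pm1}\|_{s\to s}+\|\dd\Phi^{\pm1}\|_{-s-1\to-s-1}\lesssim1,\label{nf1}\\
\|\dd^2\Phi^{\pm1}\|_s+\|\dd^2X_Z\|_s\lesssim K^C,\qquad
\|R\|_s+\|\dd R\|_{s\to s}\lesssim\eps^M .\label{nf2}
\end{gather}
\end{proposition}

\begin{proof}
We follow the usual Birkhoff procedure \cite{BaG}, and we check that the powers of $K$ do not depend on $s$. Say that a homogeneous polynomial $F$ of degree $j\ge3$ on $E_K$ is \emph{admissible} if
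\[
\|X_F(U)\|_s\lesssim_sK^C\|U\|_s^{j-1}\qquad\text{for all }s\ge1 .
\]
The restrictions of the $H_j$ are admissible, because $H^s$ is an algebra and $\partial_x$ costs a factor $K$. By polarization, the bracket of two admissible polynomials is admissible.

The rotations $z_a\mapsto e^{i\theta_a}z_a$ are symplectic and preserve all the norms $\|\cdot\|_s$. Hence the Fourier components $F_h$ of $F$ with respect to $\theta$ satisfy the same bound as $F$. Only those with $|h|_1\le j$ are nonzero, and there are at most $(4K+1)^j$ of them. Set $m_n=h_{n,+}+h_{n,-}$ and $l_n=h_{n,+}-h_{n,-}$. Then
\begin{equation}\label{hw}
h\cdot\omega=D_{j_0,m,l}\qquad\text{with }j_0=\sum nm_n .
\end{equation}
The bracket with $H_2$ multiplies $F_h$ by $\pm i\,h\cdot\omega$. So by \eqref{NRK}, if $j\le M+2$, there is a real admissible $\chi$ such that $\{H_2,\chi\}+F$ is the sum of the $F_h$ with $m=0$. This sum commutes with the $J_n$.

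We apply this to $H_2+\dots+H_{M+2}$ in the degrees $3,\dots,M+2$ successively. We let $\Phi$ be the composition of the time one flows of the corresponding $\chi$. The maps $\Phi^{\pm1}$ are holomorphic on a complex ball of radius $c_sK^{-C}$ for the norm $\|\cdot\|_s$, on which $\|\Phi^{\pm1}(\zeta)-\zeta\|_s\lesssim K^C\|\zeta\|_s^2$. The transformed vector field is $X_Z$ plus a holomorphic field which vanishes to order $M+2$ and is $O(K^C)$ on this ball.

The Schwarz lemma and the Cauchy estimates give all the bounds in $\|\cdot\|_s$ for these terms. The Taylor remainder of $\Pi_KX$ is $O(K\|U\|_s^{M+2})$ and its differential is $O(K\|U\|_s^{M+1})$, so its pull-back also satisfies \eqref{nf2}. Finally, the inverse of a linear symplectic map is its symplectic adjoint. This gives the bound in $\|\cdot\|_{-s-1}$.
\end{proof}

\section{Control of the small divisors}\label{SD}

\subsection{Stability by perturbations}

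\begin{lemma}\label{stab}
Let $c_*$ have a non-resonant shape and let $M$ be given. There exist $\nu,\tau>0$ such that, if $\delta$ and $\eps$ are small enough, \eqref{NRK} holds for the shape of any $c$ satisfying $\|c-c_*\|_{L^\infty}\lesssim\eps$.
\end{lemma}

\begin{proof}
By the min-max principle, $\omega_n^\pm$ changes by $O(n\eps)$ when $c_*$ is replaced by $c$. So the divisors in \eqref{NRK} change by $O(K\eps)=o(K^{-\tau})$.
\end{proof}

\subsection{Some preparatory lemmas}
The Liouville transformation shows that the numbers $\lambda_n^\pm=(\omega_n^\pm)^2$ are the positive eigenvalues of the Hill operator
\[
-\partial_y^2+q\quad\text{on }L^2(\T),\qquad q=\tfrac12\sigma''+\tfrac14(\sigma')^2 .
\]
We use the following classical facts.

\smallskip\noindent{\bf (F1)} The $\lambda_n^\pm$ are the min-max values of $\int e^\sigma f'^2/\int e^\sigma f^2$. So $\omega_n^\pm$ is $O(n)$-Lipschitz on bounded sets of $\sigma\in L^\infty$. Distinct pairs never meet, so $\alpha_n$ and $\gamma_n^2$ are real analytic functions of $\sigma\in C^2$ \cite[Ch.~VII]{Kato}.

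\smallskip\noindent{\bf (F2)} Let $q$ range over a complex ball of $L^\infty$ and let $n$ be large. The Riesz projector on the disc $|\lambda-n^2|\le n/2$ and Kato's transformation \cite[Ch.~II, VII]{Kato} reduce the operator to a $2\times2$ matrix $n^2+q_n+O(1/n)$. This matrix is holomorphic in $q$, and it is real symmetric for real $q$. Here $q_n$ is the compression of $q$ to the span of $\cos ny$ and $\sin ny$. In particular, $n\alpha_n$ is holomorphic and bounded on this ball. Moreover, for real $q$,
\[
\lambda_n^\pm=n^2+a_n\pm|\beta_n|,
\]
where $a_n$ and $\beta_n$ are bounded and, by the Cauchy estimates, $a_n-\hat q_0$ and $\beta_n-\hat q_{2n}$ are $O(1/n)$-Lipschitz on bounded sets of $q\in L^\infty$.

\smallskip\noindent{\bf (F3)} (\cite[\S1.5]{Mar}, \cite{KST}) For each $N$, uniformly on bounded sets of $C^\infty$,
\begin{equation}\label{asy}
n\alpha_n=\sum_{i=0}^NA_in^{-2i}+O(n^{-2N-2}).
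\end{equation}
Each $A_i$ is a polynomial in the means of monomials in $q,q',\dots$. It is homogeneous of weight $2i+2$ when $q^{(j)}$ is given the weight $j+2$.

\smallskip\noindent{\bf (F4)} (\cite{KM,Pos}) If $|\hat q_p|\le Be^{-b|p|}$ for all $p$, then $\gamma_n\le B'e^{-b'n}$ for all $n$, where $B',b'>0$ depend only on $B,b>0$.

\smallskip
For $\sigma=t\cos py$, we have $q=-\frac12tp^2\cos py+\frac14t^2p^2\sin^2py$. If $p\ne2n$, second order perturbation theory gives
\[
\frac{\lambda_n^++\lambda_n^-}2=n^2+\frac{t^2p^2}8+\frac{t^2p^4}{16}\cdot\frac2{4n^2-p^2}+O(t^3).
\]
Therefore
\begin{equation}\label{second}
\alpha_n=\frac{p^2n}{4(4n^2-p^2)}\,t^2+O(t^3),\qquad\gamma_n=O(t^2)\qquad(p\ne2n).
\end{equation}
If $p=2n$, then $\alpha_n=O(t^2)$ and $\gamma_n=n|t|/2+O(t^2)$.

We denote by $\partial_p$ the derivative with respect to $\sigma$ in the direction $\cos py$.

\begin{lemma}\label{hess}
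Let $\mathcal B$ be a bounded subset of $C^\infty$ and let $d\ge1$. There exist $p_0$, $n_*$ and $b>0$ with the following property. For each $m\ne0$ supported in $[n_*,K]$ with $|m|_1\le d$, there exists $p\le dp_0$ such that
\[
|\partial_p^2(m\cdot\alpha)|\ge bK^{-3d}\qquad\text{on }\mathcal B .
\]
\end{lemma}

\begin{proof}
\emph{$\bullet$ Step 1: the coefficients $A_i$.} Fix $p$ and consider the segments $\sigma+t\cos py$, with $\sigma\in\mathcal B$ and $|t|\le1$. On them, the remainder in \eqref{asy} is $O(n^{-2N-2})$, and by (F2) it is bounded in $C^4$ with respect to $t$. By interpolation, its second derivative is $O(n^{-N})$.

Each term of $A_i$ is a product of means of monomials in $\sigma',\sigma'',\dots$, with $2i+2$ derivatives in total. The terms of degree at least $3$ in $\sigma$ contribute $O(p^{2i+1})$ to $\partial_p^2A_i$. The contribution of the quadratic terms does not depend on $\sigma$. We read it at $\sigma=0$ by expanding \eqref{second} in powers of $1/n$. Thus
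\begin{equation}\label{Ai}
\partial_p^2A_i=\frac{p^{2i+2}}{8\cdot4^i}\big(1+O(1/p)\big)\qquad\text{on }\mathcal B .
\end{equation}
The matrix $(j^{2i+2})_{1\le j\le d,\,0\le i<d}$ is invertible. So we can fix $p_0$ so large that, for each $(b_i)_{i<d}$, there exists $p\in\{p_0,2p_0,\dots,dp_0\}$ satisfying
\begin{equation}\label{vdm}
\Big|\sum_{i<d}b_i\,\partial_p^2A_i\Big|\gtrsim\max_i|b_i|\qquad\text{on }\mathcal B .
\end{equation}

\emph{$\bullet$ Step 2: divided differences.} Let $n_1,\dots,n_e$ be the points of the support of $m$. Set $x_a=n_a^{-2}$ and $f(x_a)=n_a\alpha_{n_a}$. Newton's interpolation formula gives
\[
m\cdot\alpha=\sum_{i<e}b_i\,f[x_1,\dots,x_{i+1}],\qquad b_i=\sum_a\frac{m_{n_a}}{n_a}\prod_{a'\le i}(x_a-x_{a'}).
\]
We have $|x_a-x_{a'}|\ge n_a^{-3}/2$ for $a'\neq a$. Only $a=e$ contributes to $b_{e-1}$, so $|b_{e-1}|\gtrsim K^{-3d}$.

We use \eqref{asy} with $N=3d+1$. The polynomial part contributes $\partial_p^2A_i+O(n_*^{-2})$ to $\partial_p^2f[x_1,\dots,x_{i+1}]$. The remainder contributes $O(\sum_an_a^{3d-N})=O(1/n_*)$. If $n_*$ is large enough, the lemma follows from \eqref{vdm}.
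\end{proof}

\subsection{Probability estimates}
We take $\sigma$ as in Theorem \ref{proba}. The events
\[
\Omega_B=\{\forall p,\ |g_p|\le Bp^2\}
\]
are product sets, and their union has probability one. On $\Omega_B$, the shape $\sigma$ ranges over a bounded subset of $C^\infty$ and (F4) applies. In this subsection the constants may depend on $B$, $d$, $\kappa$ and the laws of the $g_p$. We always assume that $|m|_1+|l|_1\le d$.

\begin{lemma}\label{low}
If $m\ne0$ is supported in $[n_*,K]$, then for all $\eta>0$,
\[
\mathbb P(\Omega_B\cap\{|m\cdot\alpha|\le\eta\})\lesssim(\eta K^{3d})^{1/2}.
\]
\end{lemma}

\begin{proof}
If $|f''|\ge b$ on an interval, then $\{|f|\le\eta\}$ has measure $O(\sqrt{\eta/b})$. We apply this in the variable $\mathrm{Re}\,g_p$, where $p\le dp_0$ is given by Lemma \ref{hess}. Then we integrate in the other variables.
\end{proof}

\begin{lemma}\label{high}
If $n_*$ is large enough and $l_n\ne0$ for some $n\ge n_*$, then for all $\eta>0$,
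\[
\mathbb P(\Omega_B\cap\{|D_{j,m,l}|\le\eta\})\lesssim\eta\,e^{4\kappa n}.
\]
\end{lemma}

\begin{proof}
We fix all the variables except $\zeta=e^{-2\kappa n}g_{2n}$, which ranges over a disc and has density $O(e^{4\kappa n})$. All Lipschitz constants are taken with respect to $\zeta$. The potential is
\[
q=-2n^2\,\mathrm{Re}(\zeta e^{2iny})+\tilde q,
\]
where $\tilde q$ is $O(n)$-Lipschitz with values in $L^\infty$.

Let $n'\ne n$. If $n'\le n^{2/3}$, then $\omega_{n'}^\pm$ is $O(n^{2/3})$-Lipschitz by (F1). If $n'\ge n^{2/3}$, then by (F2) its Lipschitz constant is $O((n+n^2/n')/n')$, which is again $O(n^{2/3})$.

For the index $n$, (F2) shows that $a_n$ and $\beta_n+n^2\zeta$ are $O(n)$-Lipschitz. It follows that $\omega_n^\pm\mp|\beta_n|/2n$ is $O(1)$-Lipschitz. Hence
\[
D_{j,m,l}=\frac{l_n}{2n}|\beta_n|+G,\qquad\mathrm{Lip}\,G\lesssim n^{2/3}.
\]
For large $n$, the map $\zeta\mapsto\beta_n$ has a $2n^{-2}$-Lipschitz inverse. As a function of $\beta_n$, $G$ is $O(n^{-4/3})$-Lipschitz, and we extend it to $\mathbb C$ with the same constant. Then $D_{j,m,l}$ is monotone on each ray issuing from $\beta_n=0$, with slope at least $1/4n$. Since $\beta_n$ is bounded, the set $\{|D_{j,m,l}|\le\eta\}$ has area $O(n\eta)$ in the variable $\beta_n$. So it has area $O(\eta)$ in the variable $\zeta$.
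\end{proof}

\begin{lemma}\label{nonzero}
If $(j,m,l)\ne0$, then $D_{j,m,l}\ne0$ almost surely.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the product of the $D_{j,m,l'}$ over all the choices of signs $l'_n=\pm l_n$. By (F1), it is a real analytic function of $\sigma\in C^2$.

We claim that $\mathcal D(\sigma_*)\neq0$ for some trigonometric polynomial $\sigma_*$. If $j\ne0$, take $\sigma_*=0$. If $j=0$ and some $l_n$ is nonzero, take $\sigma_*=t\cos2ny$ with $t$ small. If $j=0$ and $l=0$, take $\sigma_*=t\cos py$ with $t$ small and $p$ an odd integer such that $\sum m_nn/(4n^2-p^2)\ne0$. Such a $p$ exists because this rational function of $p$ is nonzero. In the last two cases the claim follows from \eqref{second} and the line after it.

Let $\sigma_{>P}$ be the part of $\sigma$ with frequencies above $P$. As $P\to\infty$, the probability that $\mathcal D(\sigma_*+\sigma_{>P})\ne0$ tends to one. On this event, and for $P\ge\deg\sigma_*$, $\mathcal D$ is a nonzero analytic function of $(g_1,\dots,g_P)$. Its zero set is then negligible, and we conclude by Fubini's theorem.
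\end{proof}

\begin{proof}[Proof of Theorem \ref{proba}]
Fix $B$ and $d$. First consider $(m,l)$ supported in $[n_*,\infty)$, with $m\ne0$, and write $K=K_{m,l}$. We estimate the probability $P_{m,l}$ of $\Omega_B\cap\{|D_{0,m,l}|\le K^{-\tau}\}$.

Let $A>0$. If $l_n\neq0$ for some $n\le A\log K$, then Lemma \ref{high} gives $P_{m,l}\lesssim K^{4\kappa A-\tau}$. Otherwise, (F4) gives $|l\cdot\gamma|\lesssim K^{-b'A}$ on $\Omega_B$, and Lemma \ref{low} gives
\[
P_{m,l}\lesssim\big((K^{-\tau}+K^{-b'A})K^{3d}\big)^{1/2}.
\]
Choosing $A$ and then $\tau$ large enough, we get $P_{m,l}\lesssim K^{-d-2}$ in both cases. There are $O(K^d)$ pairs $(m,l)$ for each $K$. By the Borel--Cantelli lemma, almost surely on $\Omega_B$, only finitely many of these pairs satisfy $|D_{0,m,l}|\le K^{-\tau}$.

Consider such a $\sigma$, for which the conclusion of Lemma \ref{nonzero} also holds for all $(j,m,l)\neq0$. Suppose that \eqref{NR} fails with this $\tau$ for every $\nu$. Then there is a sequence of triples with $(j,m)\ne0$, $K_{m,l}\to\infty$ and $K_{m,l}^\tau D_{j,m,l}\to0$.

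The integers $j$ are bounded. After extracting a subsequence, $j$ is constant and $(m,l)=(m',l')+(m'',l'')$, where $(m',l')$ is constant and the support of $(m'',l'')$ goes to infinity. Since $\alpha_n,\gamma_n\to0$, we get $D_{j,m',l'}=0$, and therefore $(j,m',l')=0$. So $j=0$, $m\neq0$, and $(m,l)$ is eventually supported in $[n_*,\infty)$. This contradicts the previous paragraph.
\end{proof}

\section{The modified energies and their properties}\label{ME}

In this section, $U$ is a smooth solution of \eqref{sys} and $V=(V_1,V_2)$ is a $C^1$ curve in $E_K$. We set $Y=U-V$ and $e=\partial_tV-X(V)$. We assume that
\begin{equation}\label{ref}
\|V\|_{\rho'}\lesssim\eps,\qquad\|e\|_{\rho'}+\|Y\|_k\le\eps^{M+1}
\end{equation}
for some $\rho'\ge k+3$. The sound speeds of $V$ and $U$ are denoted by
\[
c=\sqrt{\partial_w^2W(x,V_1)},\qquad\tilde c=\sqrt{\partial_w^2W(x,V_1+Y_1)} .
\]
Let $f$ be a smooth function of $x$ and of finitely many derivatives of $V$. We denote by $f'$ the function obtained by computing $\partial_tf$ and replacing $\partial_tV$ with $X(V)$. It is of the same type as $f$. If $\rho'$ is large enough in terms of $f$, then $\partial_tf=f'+O(\eps^{M+1})$.

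\subsection{The characteristics}

\begin{lemma}\label{char}
There exist functions $\varrho_\pm(t,x)$ such that
\[
\|\varrho_\pm-c_0^{-1}\|_{W^{1,\infty}}\lesssim\eps^{3/4},\qquad
\|\partial_t\varrho_\pm\pm\partial_x(c\varrho_\pm)\|_{L^\infty}\lesssim\eps^M .
\]
\end{lemma}

\begin{proof}
Let $y$ be the travel time of $c_0$, so that $c\,\partial_x=(c/c_0)\partial_y$. We look for $\phi=\phi_1+\dots+\phi_M$, where $\phi_j$ is a homogeneous polynomial of degree $j$ on $E_K$ with values in $C^\infty(\T)$. We want the expression
\begin{equation}\label{straight}
\dd\phi(V)\,\Pi_KX(V)\pm\frac c{c_0}\big(1+\partial_y\phi(V)\big)
\end{equation}
to be independent of $y$, up to terms of degree $M+1$.

Its term of degree $j\geq1$ is $\dd\phi_j\,X_{H_2}\pm\partial_y\phi_j+F_j$, where $F_j$ depends only on $\phi_1,\dots,\phi_{j-1}$. Consider a monomial in $z,\bar z$ with rotation index $h$, multiplied by $e^{ipy}$. The operator acting on $\phi_j$ multiplies it by $-i(h\cdot\omega\mp p)$. If $p\ne0$, then by \eqref{hw} the number $h\cdot\omega\mp p$ is one of the divisors in \eqref{NRK}. Indeed, either $m\ne0$, or $m=0$ and its integer part $j_0\mp p$ is nonzero.

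So there is a unique $\phi_j$ of zero mean in $y$ which cancels all the terms of $F_j$ with $p\ne0$, and it is real. There are at most $K^C$ monomials. By induction, their coefficients in $\phi_j$ are $O(K^C)$ in $H^{M+4-j}(\T)$.

It follows that $\|\phi(V)\|_{H^4}\lesssim K^C\eps$, and that \eqref{straight} is a function of $t$ up to $O(K^C\eps^{M+1})$ in $H^2$. Since $\partial_tV=\Pi_KX(V)+\Pi_Ke$, the same is true of $(\partial_t\pm c\,\partial_x)(y+\phi(V))$. We take $\varrho_\pm=\partial_x(y+\phi(V))$.
\end{proof}

\subsection{The energy of order $k$}

\begin{proposition}\label{top}
There exists a quantity $\mathcal E(t)\simeq\|Y(t)\|_k^2$ such that
\[
|\partial_t\mathcal E|\lesssim\mathfrak r\,\|Y\|_k,\qquad\text{where}\quad\mathfrak r=\|Y\|_{k-1}+\eps^M\|Y\|_k+\|e\|_k .
\]
\end{proposition}

\begin{proof}
Set $a=\partial_x^kY_1$ and $b=\partial_x^kY_2$. By the Leibniz rule and the Moser estimates, we have in $L^2$
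\[
\partial_ta=\partial_xb+O(\mathfrak r),\qquad
\partial_tb=\tilde c^2\partial_xa+(k+1)\,\partial_x(c^2)\,a+O(\mathfrak r).
\]
By \eqref{ref} and the equation for $Y_1$, the function $\tilde c-c$ and its first derivatives in $t$ and $x$ are $O(\eps^M)$ in $L^\infty$. So the Riemann variables $Q_\pm=b\mp\tilde ca$ satisfy
\[
(\partial_t\pm\tilde c\,\partial_x)Q_\pm=\frac{h_\pm}{2c}(Q_--Q_+)+O(\mathfrak r),\qquad h_\pm=(2k+1)c\,\partial_xc\mp c' .
\]
We introduce the weights $\Theta_\pm=c^{-1}\varrho_\pm^{-2k-1}$. Lemma \ref{char} gives
\[
(\partial_t\pm c\,\partial_x)\log\Theta_\pm=\pm2k\,\partial_xc-c'/c+O(\eps^M).
\]
This can be rewritten as
\[
\partial_t\Theta_\pm\pm\partial_x(c\,\Theta_\pm)\mp\Theta_\pm h_\pm/c=O(\eps^M).
\]
Hence the diagonal terms cancel in the energy identity, and we get
\[
\partial_t\sum_\pm\int\Theta_\pm Q_\pm^2=\int G\,Q_+Q_-+O(\mathfrak r\|Y\|_k),\qquad G=\frac{\Theta_+h_+-\Theta_-h_-}c .
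\]
The function $G$ and its first derivatives in $t$ and $x$ are bounded. Moreover $Q_+Q_-=b^2-\tilde c^2a^2$. One integration by parts then gives
\[
\partial_t\int G\,b\,\partial_x^{k-1}Y_1=\int G\,Q_+Q_-+O(\mathfrak r\|Y\|_k).
\]
Finally, $|\partial_t\|Y\|_{H^{k-1}}^2|\lesssim\mathfrak r\|Y\|_k$. So, for a large enough constant $C_0$, we can take
\[
\mathcal E=\sum_\pm\int\Theta_\pm Q_\pm^2-\int G\,b\,\partial_x^{k-1}Y_1+C_0\|Y\|_{H^{k-1}}^2 .\qedhere
\]
\end{proof}

\subsection{The wave action}
We use the standard pseudo-differential calculus on $\T$ \cite[Ch.~7]{Tay}. In it, each operator norm is controlled by finitely many seminorms of the symbols.

\begin{proposition}\label{action}
Let $\rho\ge1$ be an integer. If $\rho'$ is large enough in terms of $\rho$, there exists a quantity $\mathcal N(t)\simeq\|Y(t)\|_{-1/2}^2$ such that
\[
|\partial_t\mathcal N|\lesssim\|Y\|_{-\rho}^2+\eps^M\|Y\|_k^2+\|e\|_k\|Y\|_k .
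\]
\end{proposition}

\begin{proof}
\emph{$\bullet$ Step 1: the Riccati equation.} Let $A=-\partial_xc^2\partial_x$. We solve
\[
\cP'+\cP^2+A=0
\]
in formal symbols $\sum_{j\ge0}p_j(x,\eta)$. Here $p_j$ is homogeneous of degree $1-j$ in $\eta$ and depends on finitely many derivatives of $V$. We take $p_0=ic|\eta|$. The equation in degree $2-j$ expresses $2p_0p_j$ in terms of $p_0,\dots,p_{j-1}$. So there is a unique formal solution with this principal symbol.

The transpose of a solution, for the bilinear form $\int fg$, is a solution with the same principal symbol. Hence the formal solution is symmetric.

We quantize $\sum_{j\le2\rho}p_j$, cut off near $\eta=0$. We take the symmetric part of this operator and add $iC_0\langle\partial_x\rangle^{-2\rho}$. This gives an operator $\cP=\cR+i\cS$, where $\cR$ and $\cS$ are real and symmetric, such that $\cP'+\cP^2+A$ has order $1-2\rho$.

The principal symbol of $\cS$ is $c|\eta|$. By G\aa rding's inequality and interpolation, $\langle\cS f,f\rangle\simeq\|f\|_{H^{1/2}}^2$ if $C_0$ is large enough. By elliptic regularity and duality, $\cS^{-1}$ maps $H^{-\rho}$ into $H^{1-\rho}$. If $\rho'$ is large enough, all these bounds are uniform, and
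\begin{equation}\label{ric}
E:=\partial_t\cP+\cP^2+A=E_1+E_2,
\end{equation}
where $E_1:H^{1-\rho}\to H^{\rho-1}$ is bounded and $E_2=\partial_t\cP-\cP':H^{1/2}\to H^{-1/2}$ has norm $O(\eps^M)$.

\emph{$\bullet$ Step 2: the conservation law.} Write $Y_1=\partial_x\xi$, with $\xi$ of zero mean. Then
\[
\partial_t\xi=Y_2+\partial_x^{-1}F_1,\qquad\partial_tY_2=-A\xi+F_2,
\]
where $\|F\|_0\lesssim\|e\|_0+\|Y\|_1^2$. Set $\psi=Y_2-\cP\xi$ and
\[
\mathcal N=\langle\cS^{-1}\psi,\psi\rangle=\big\langle\cS^{-1}(Y_2-\cR\xi),Y_2-\cR\xi\big\rangle+\langle\cS\xi,\xi\rangle ,
\]
where the brackets denote the Hermitian product of $L^2$. This quantity is equivalent to $\|Y\|_{-1/2}^2$. We have
\[
\partial_t\psi=-\cP\psi-E\xi+\tilde F,\qquad\tilde F=F_2-\cP\partial_x^{-1}F_1 .
\]
Let $\varphi=\cS^{-1}\psi$. We have $2\,\mathrm{Re}\langle\cP\cS\varphi,\varphi\rangle=\langle(\cR\cS+\cS\cR)\varphi,\varphi\rangle$. Moreover, $\partial_t\cS+\cR\cS+\cS\cR$ is the imaginary part $\mathrm{Im}\,E$ of the operator $E$. Therefore
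\[
\partial_t\mathcal N=-\langle(\mathrm{Im}\,E)\varphi,\varphi\rangle+2\,\mathrm{Re}\langle\tilde F-E\xi,\varphi\rangle .
\]
The functions $\xi$ and $\varphi$ are $O(\|Y\|_{-\rho})$ in $H^{1-\rho}$ and $O(\|Y\|_{-1/2})$ in $H^{1/2}$. We conclude with \eqref{ric} and \eqref{ref}.
\end{proof}

\section{Description of the dynamics}\label{DY}

\subsection{Dynamical consequences of the normal form}

\begin{theorem}\label{dyn}
Let $r\ge1$ and $k\ge2$ be integers, and set $M=(2k+3)r+3$. Given $\tau$, for each small enough $\delta>0$ there exists $s$ such that the following holds for $\eps$ small enough. If \eqref{NRK} holds with $K=\eps^{-\delta}$, and if $U(0)$ is smooth with $\|U(0)\|_s\le\eps$, then the solution of \eqref{sys} is smooth for $|t|\le\eps^{-r}$ and satisfies
\[
\|U(t)\|_k\lesssim\eps,\qquad\sum_{n\geq1}n^{2k+1}|J_n(U(t))-J_n(U(0))|\lesssim\eps^{5/2}.
\]
\end{theorem}

\subsubsection{Setting of the proof}
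By reversibility, we only consider $t\ge0$. The system \eqref{sys} is symmetrizable hyperbolic. So a smooth solution can be continued as long as it stays small in $H^2$ \cite[Ch.~16]{Tay}.

We set $T=\eps^{-r}$ and $L=K^{1/2}$. We first choose an integer $\rho\geq k+1$ such that $L^{k+1-\rho}\le\eps^M$. Then we choose $\rho'\ge\rho+3$ as in Proposition \ref{action}. Finally, we choose $s>\rho'$ so large that
\begin{equation}\label{mu}
\mu:=L^{k-s}\qquad\text{satisfies}\qquad K^{\rho'}\mu^{1/2}\le\eps^{M+2}.
\end{equation}
These three indices do not depend on $\eps$. We decompose the solution as follows:
\[
\zeta=\Phi^{-1}(\Pi_KU),\quad\zeta^\flat=\Pi_L\zeta,\quad\zeta^\sharp=\zeta-\zeta^\flat,\quad V=\Phi(\zeta^\flat),\quad Y=U-V .
\]
By \eqref{nf1}, we have $\|\zeta(0)\|_s\le2\eps$, and so $\|Y(0)\|_k\lesssim\mu$. We argue by bootstrap. We assume that on some interval $[0,t_1]$, with $t_1\le T$,
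\begin{equation}\label{boot}
\|\zeta^\flat\|_s\le4\eps,\qquad\|Y\|_k\le\mu^{1/2}.
\end{equation}
Then $\|V\|_s+\|U\|_k\lesssim\eps$. So Proposition \ref{nf} applies at $\zeta$ and $\Pi_KU$ with the index $k$. It applies at $\zeta^\flat$ and $V$ with any index between $1$ and $s$.

Since $\Pi_KY=\Phi(\zeta)-\Phi(\zeta^\flat)$, we have $\|\zeta^\sharp\|_k\lesssim\|Y\|_k$. Note also that $K^C\|Y\|_k^2\le\eps^M\|Y\|_k$.

\subsubsection{The rough part has almost no low frequencies}
By Taylor's formula,
\[
Y=(1-\Pi_K)Y+\dd\Phi(\zeta^\flat)\zeta^\sharp+O(K^C\|Y\|_k^2)\qquad\text{in }H^k .
\]
Both $(1-\Pi_K)Y$ and $\zeta^\sharp$ are supported on the modes $n>L$. By \eqref{nf1}, $\dd\Phi(\zeta^\flat)$ is bounded for the norm $\|\cdot\|_{-\rho}$. Hence
\begin{equation}\label{weak}
\|Y\|_{-\rho}\lesssim\eps^M\|Y\|_k .
\end{equation}

\subsubsection{Dynamics of the smooth part}
We have $\partial_t\zeta=\mathcal X(\zeta)+g$, where
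\[
g=\dd(\Phi^{-1})(\Pi_KU)\,\Pi_K\big[X(U)-X(\Pi_KU)\big].
\]
We expand around $V$ and use $(1-\Pi_K)V=0$. This gives, in $H^k$,
\[
g=\dd(\Phi^{-1})(V)\,\Pi_K\,\dd X(V)\,(1-\Pi_K)Y+O(K^C\|Y\|_k^2).
\]
Since $V$ is bounded in $H^s$, the operator $\dd X(V)$ maps $H^{-\rho}$ into $H^{-\rho-1}$. By \eqref{nf1}, the first term is therefore $O(K^{-\rho}\|Y\|_k)$ in $H^{-\rho-1}$. Since $K=L^2$, we get
\[
\|\Pi_Lg\|_k\lesssim L^{k+\rho+1}K^{-\rho}\|Y\|_k+K^C\|Y\|_k^2\lesssim\eps^M\|Y\|_k .
\]
Since $Z$ commutes with the $J_n$, it is even with respect to $\zeta^\sharp$. Hence $X_Z(\zeta^\flat)\in E_L$, and $\Pi_LX_Z(\zeta)-X_Z(\zeta^\flat)$ is $O(K^C\|\zeta^\sharp\|_k^2)$ in $H^k$. Using the bound \eqref{nf2} on $\dd R$, we obtain
\begin{equation}\label{flat}
\partial_t\zeta^\flat=X_Z(\zeta^\flat)+\Pi_LR(\zeta^\flat)+f,\qquad f\in E_L,\qquad\|f\|_k\lesssim\eps^M\|Y\|_k .
\end{equation}
Applying $\dd\Phi(\zeta^\flat)$ to this equation, we find
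\[
e=\partial_tV-X(V)=\dd\Phi(\zeta^\flat)\big[f-(1-\Pi_L)R(\zeta^\flat)\big]-(1-\Pi_K)X(V).
\]
Now $R(\zeta^\flat)$ is bounded in $H^s$ and $X(V)$ is bounded in $H^{s-1}$. Consequently
\begin{equation}\label{err}
\|e\|_k\lesssim\mu+\eps^M\|Y\|_k,\qquad\|e\|_{\rho'}\lesssim K^{\rho'}\mu^{1/2}.
\end{equation}
In view of \eqref{mu}, the assumptions \eqref{ref} are satisfied.

\subsubsection{Control of the rough part}
Let $y_j=\sup_{[0,t_1]}\|Y\|_j$. Proposition \ref{action}, together with \eqref{weak} and \eqref{err}, gives
\[
y_{-1/2}^2\lesssim T(\mu^2+\mu y_k+\eps^My_k^2).
\]
Proposition \ref{top} gives $y_k^2\lesssim\mu^2+Ty_k(y_{k-1}+\eps^My_k+\mu)$, and so $y_k\lesssim T(\mu+y_{k-1})$. By interpolation,
\[
y_{k-1}\le y_k^{1-\theta}y_{-1/2}^\theta\qquad\text{with }1/\theta=k+1/2 .
\]
Young's inequality then gives $y_k\lesssim T\mu+T^{k+1/2}y_{-1/2}$. Therefore
\[
y_k^2\lesssim T^{2k+2}(\mu^2+\mu y_k+\eps^My_k^2).
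\]
Since $T^{2k+3}\eps^M=\eps^3$, we conclude that
\begin{equation}\label{Yfinal}
y_k\lesssim T^{2k+2}\mu=o(\mu^{1/2}).
\end{equation}

\subsubsection{Control of the smooth part}
The field $X_Z$ preserves each $J_n$. By \eqref{nf2}, \eqref{flat} and \eqref{Yfinal}, the other terms in \eqref{flat} satisfy
\[
\int_0^{t_1}\|\Pi_LR(\zeta^\flat)+f\|_s\,\dd t\lesssim T\eps^M(1+L^{s-k}y_k)\lesssim T^{2k+3}\eps^M=\eps^3 .
\]
Hence $\|\zeta^\flat\|_s\le3\eps$. Together with \eqref{Yfinal}, this improves \eqref{boot}, which therefore holds on $[0,T]$.

The same estimate shows that $\sum n^{2k+1}|J_n(\zeta^\flat(t))-J_n(\zeta^\flat(0))|\lesssim\eps^4$. Since $\|U-\zeta^\flat\|_k\lesssim\eps^{7/4}$, Theorem \ref{dyn} follows. \qed

\subsection{Proof of Theorem \ref{main}}\label{end}
Consider an initial datum as in the statement, with entropy $S$. Since $\partial_v\pp<0$, the implicit function theorem provides a constant $\bar\pp$ and a smooth function $\bar v$ such that
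\[
\pp(\bar v,S)=\bar\pp,\qquad\int\bar v=\int v(0),\qquad\|\bar v-v_*\|_{H^{s_0}}\lesssim\eps .
\]
We subtract from $u$ its mean, which is constant in time and $O(\eps)$. We set $w=v-\bar v$ and
\[
W(x,w)=\int_0^w\big(\bar\pp-\pp(\bar v(x)+w',S(x))\big)\,\dd w' .
\]
Let $c$ be the sound speed of the state $(\bar v,0,S)$. Multiplying $t$ by $\bar c$, and dividing $u$ by $\bar c$ and $W$ by $\bar c^2$, we obtain the system \eqref{sys} with $c_0=c/\bar c$.

The function $c$ is $O(\eps)$-close to the sound speed of $(v_*,0,S_*)$. So Lemma \ref{stab} gives \eqref{NRK}, with constants $\nu,\tau$ that do not depend on the datum. We apply Theorem \ref{dyn} with $r+1$ in place of $r$ and a constant multiple of $\eps$ in place of $\eps$. Its constants involve only finitely many derivatives of $W$, so they are uniform with respect to the datum once $s_0$ is large enough. This proves Theorem \ref{main}. \qed

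\end{document}
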